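\documentclass[a4paper,12pt]{amsart}
\usepackage[margin=2cm]{geometry}
\usepackage{amssymb,amsmath,mathtools}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Kk}{\mathcal{K}}
\newcommand{\Mm}{\mathcal{M}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Multiplier algebras of simple $C^*$-algebras of real rank zero}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that two conjectures of Brown and Pedersen fail for simple $C^*$-algebras: there is a simple, separable, stably finite $C^*$-algebra of real rank zero with trivial $K_1$-group for which neither the multiplier algebra nor the corona algebra has real rank zero. We first show that, under a cancellation hypothesis, the only obstruction beyond $K_1$ is the kernel of the map in $K_0$ induced by the inclusion of an ideal. We then replace this kernel by an unstable obstruction that needs no ideals, and carry it into a simple algebra of real rank zero by adjoining one projection at a time. We finish with examples.
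\end{abstract}

\maketitle

\section{Introduction}

In this paper we settle the simple case of two conjectures of Brown and Pedersen \cite{BP} about the real rank of multiplier algebras and corona algebras.

A unital $C^*$-algebra has real rank zero if every self-adjoint element is a limit of invertible self-adjoint elements. For the multiplier algebra $\Mm(A)$ of a $\sigma$-unital $C^*$-algebra $A$ of real rank zero, this property amounts to a Weyl--von Neumann theorem: self-adjoint multipliers can be diagonalised modulo $A$. Brown and Pedersen conjectured that for such $A$ the algebra $\Mm(A)$ has real rank zero whenever $K_1(A)=0$, and that the corona algebra $\Mm(A)/A$ always has real rank zero. Zhang \cite{Zhang} treated purely infinite simple algebras. Lin \cite{Lin93,Lin95} proved the first statement for algebras of stable rank one, and the second for simple algebras of stable rank one.

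Neither statement holds in general. Following earlier work of Osaka, Thiel \cite{Thiel} found a separable nuclear counterexample with trivial $K$-theory. The trouble comes from ideals: real rank zero passes from $\Mm(A)$ to $\Mm(A/I)$, while triviality of $K_1$ need not pass from $A$ to $A/I$. This mechanism is unavailable for simple algebras, and as far as we know both conjectures have remained open for them.

A similar obstruction appears in the way that an Huef, Ng and Sims \cite{aHNS} analyse stable finiteness of $2$-graph algebras. Building on a theorem of Spielberg \cite{Spielberg}, they locate the obstruction in the kernel of the map $K_0(I)\to K_0(A)$ induced by an ideal. They compute this kernel by reaching their algebra through inclusions that each adjoin a single generator, and following the obstruction through each inclusion. At one point they have to assume that such an inclusion $i:B\to D$ creates no new positive classes:
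\begin{equation}\label{eq:K}\tag{K}
i_*(K_0(B)_+)=i_*(K_0(B))\cap K_0(D)_+.
\end{equation}
The same kernel turns out to govern the first Brown--Pedersen conjecture as long as projections satisfy a weak cancellation law, called separativity. So a simple counterexample must rest on an obstruction that $K$-theory does not see.

Villadsen's method \cite{Villadsen} provides such obstructions in simple algebras. We use it to produce a normal element whose spectrum is a square and which is far from the invertible elements. Two problems remain. The first is that these algebras do not have real rank zero, and cutting up the underlying spaces to create projections destroys the obstruction. We therefore adjoin projections freely, one at a time. We prove that each of the resulting inclusions satisfies a strong unstable form of~\eqref{eq:K}, which we call condition~\eqref{eq:L}. The second problem is that a free construction produces many ideals, and the obstruction might die in a simple quotient. We deal with this by tightening the relations on the new projection step by step until no ideals are left. We make no claim that the resulting algebra is nuclear or exact, so our results leave the simple nuclear case undecided.

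\smallskip

We begin in Section~\ref{sec:prelims} by collecting the published results that we need. In Section~\ref{sec:K} we prove Theorem~\ref{thm:separative}: for a separative $\sigma$-unital algebra $A$ of real rank zero, $\Mm(A\otimes\Kk)$ has real rank zero exactly when $K_1(A)=0$ and all the maps $K_0(I)\to K_0(A)$ are injective.

Section~\ref{sec:embedding} contains the technical work, divided into three steps. Its outcome is Theorem~\ref{thm:embedding}, which embeds a given simple algebra in a simple algebra of real rank zero so that~\eqref{eq:L} holds. In Section~\ref{sec:main} we prove our main result, Theorem~\ref{thm:main}. It provides a simple separable algebra $A$ of real rank zero with $K_1(A)=0$, and a self-adjoint contraction in $\Mm(A)/A$ at distance $1$ from the invertible self-adjoint elements. Corollary~\ref{cor:stable} gives a stable example. Section~\ref{sec:examples} compares the two obstructions in two examples.

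\section{Preliminaries}\label{sec:prelims}

Ideals are closed and two-sided, and $\Kk$ denotes the compact operators on $\ell^2$. The positive and negative parts of a self-adjoint element $s$ are $s_+$ and $s_-$, so that $s=s_+-s_-$.

\subsection{Real rank zero}

In a unital algebra of real rank zero, each self-adjoint element is within $2\eps$ of a self-adjoint element whose spectrum misses $(-\eps,\eps)$. Hence products of such algebras have real rank zero. We also use the following results.

\begin{theorem}\label{thm:known}
Let $A$ be a $C^*$-algebra of real rank zero.
\begin{enumerate}
\item \textup{(\cite{BP})} Hereditary subalgebras and quotients of $A$ have real rank zero, as does $A\otimes\Kk$. Projections lift from quotients of $A$. If $A$ is $\sigma$-unital, then it has an increasing sequence of projections as an approximate identity.
\item \textup{(\cite{BrownInt})} If $A$ is unital, $a\in A$ is positive and $0<\alpha<\beta$, then there is a projection $p\in A$ with $\chi_{[\beta,\infty)}(a)\le p\le\chi_{(\alpha,\infty)}(a)$ in $A^{**}$.
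\item \textup{(\cite{Lin93}, \cite[Lemma~2.2]{Lin96})} If $A$ is unital, then every unitary in $A$ with trivial $K_1$-class is a limit of unitaries with finite spectrum.
\item \textup{(\cite{FR})} Suppose that $A$ is unital and $x\in A$ is normal. If $x-\lambda$ lies in the closure of the identity component of the invertible group for every $\lambda\in\C$, then $x$ is a limit of normal elements with finite spectrum.
\end{enumerate}
\end{theorem}

By~(1), the exponential map associated to an ideal $I$ of $A$ vanishes, so $K_1(I)\to K_1(A)$ is injective.

Let $V(A)$ be the monoid of Murray--von Neumann classes of projections in $A\otimes\Kk$. Following \cite{AGOP}, we call $A$ \emph{separative} if $a+c=b+c$ in $V(A)$ implies $a=b$ whenever $c\le na$ and $c\le nb$ for some $n$. Algebras of stable rank one, purely infinite simple algebras and algebras of row-finite graphs \cite{AMP} are separative; see \cite{ABCPV} for a recent discussion of this property.

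\subsection{Multiplier algebras}\label{ss:mult}

If $A$ is $\sigma$-unital, then $\Mm(A)\to\Mm(A/I)$ is surjective for every ideal $I$ \cite{PedersenSAW}. If $A$ is stable, then $K_1(\Mm(A))=0$ \cite[Proposition~12.2.1]{Blackadar}. The convex hull of any approximate identity for $A$ contains an approximate identity that is quasicentral for $\Mm(A)$ \cite[Theorem~3.12.14]{PedersenBook}.

\subsection{Left-invertible matrices}

A rectangular matrix $x$ over a unital $C^*$-algebra is \emph{left-invertible} if $x^*x$ is invertible. This is an open condition, and it is unchanged by passing to a larger algebra with the same unit. The projection $1-x(x^*x)^{-1}x^*$ depends continuously on $x$. So if a path of left-invertible matrices contains one invertible matrix, then it consists of invertible matrices.

The next lemma is a standard device from the theory of regular approximation \cite{Rordam88}.

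\begin{lemma}\label{lem:localise}
Let $F$ be a normal element of a unital $C^*$-algebra. If there is an invertible element $x$ with $\|x-F\|<1$, then there exists $w$ such that $F+w(1-F^*F)_+$ is invertible.
\end{lemma}

\begin{proof}
Let $\Delta\coloneqq x-F$ and $k\coloneqq F^*\max(F^*F,1)^{-1}$. Then $\|k\|\le1$, so $1+\Delta k$ is invertible, and $1-kF=(1-F^*F)_+$. Since $x=(1+\Delta k)F+\Delta(1-kF)$, we can take $w=(1+\Delta k)^{-1}\Delta$.
\end{proof}

\section{The \texorpdfstring{$K$}{K}-theoretic obstruction}\label{sec:K}

The theorem in this section shows where a simple counterexample cannot be found. The implication from (1) to (2) is the known obstruction discussed in the introduction. The converse adapts the approach of Friis and R{\o}rdam \cite{FR} to almost commuting elements; see also \cite{BrownIR}.

\begin{theorem}\label{thm:separative}
Let $A$ be a separative $\sigma$-unital $C^*$-algebra of real rank zero. The following are equivalent.
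\begin{enumerate}
\item $\Mm(A\otimes\Kk)$ has real rank zero.
\item $K_1(A/I)=0$ for every ideal $I$ of $A$.
\item $K_1(A)=0$, and $K_0(I)\to K_0(A)$ is injective for every ideal $I$ of $A$.
\end{enumerate}
\end{theorem}

The kernels in~(3) enter the proof through the following lemma.

\begin{lemma}\label{lem:cut}
Suppose that $A$ is separative, has real rank zero and satisfies~\textup{(3)}. For every $\eps>0$ there exists $\delta>0$ with the following property. If $q\in A$ is a projection and $T,f\in qAq$ are self-adjoint contractions with $\|[T,f]\|<\delta$, then there is a projection $p\in qAq$ such that $\|[p,T]\|$, $\|(q-p)f_+\|$ and $\|pf_-\|$ are all less than $\eps$.
\end{lemma}

\begin{proof}
Suppose first that projections $e,e'\in A$ generate the same ideal $I$ and have the same class in $K_0(A)$. By~(3) they have the same class in $K_0(I)$. So $e\oplus r\sim e'\oplus r$ for some projection $r$ over $I$, and separativity gives $e\sim e'$.

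If the lemma fails for some $\eps$, choose counterexamples $q_n,T_n,f_n$ with $\|[T_n,f_n]\|\to0$. The algebra $C\coloneqq\prod_n q_nAq_n/\bigoplus_n q_nAq_n$ has real rank zero, and $(T_n+if_n)_n$ defines a normal element $x\in C$. Each $q_nAq_n$ is Morita equivalent to an ideal of $A$, so has trivial $K_1$-group. By Theorem~\ref{thm:known}(3), each of its unitaries is within $1$ of some $\exp(ih)$ with $h=h^*$ and $\|h\|\le\pi$. Hence the invertible group of $C$ is connected.

We claim that every normal $z\in C$ is a limit of invertible elements. Let $z=u|z|$ be the polar decomposition in $C^{**}$, and fix $\eta>0$. Theorem~\ref{thm:known}(2) gives projections $p_1,p_2\in C$ with
\[
\chi_{[(j+1)\eta,\infty)}(|z|)\le p_j\le\chi_{(j\eta,\infty)}(|z|)\qquad\text{for }j=1,2.
\]
Each $up_j$ is a partial isometry in $C$. Since $u$ commutes with $|z|$, the projections $p_j'\coloneqq up_ju^*$ satisfy the same inequalities. Put $e\coloneqq1-p_2$ and $e'\coloneqq1-p_2'$. Then $e'=(1-p_1')+(p_1'-p_2')$, where $1-p_1'\le e$ and $p_1'-p_2'\sim p_1-p_2\le e$. Together with the symmetric argument, this gives
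\[
e'\precsim e\oplus e,\qquad e\precsim e'\oplus e'\qquad\text{and}\qquad 1-e\sim1-e'.
\]
Lift $e$ and $e'$ to sequences of projections. The displayed relations hold for the lifts for large $n$, so the first paragraph gives $w\in C$ with $w^*w=e$ and $ww^*=e'$. Now $up_2+w$ is unitary, and the invertible element $(up_2+w)\big((|z|-3\eta)_++\eta\big)$ is within $4\eta$ of $z$. This proves the claim.

By Theorem~\ref{thm:known}(4), $x$ is a limit of elements $T'+if'$ with $T',f'$ commuting self-adjoint elements of finite spectrum. The projection $\chi_{(0,\infty)}(f')$ commutes with $T'$, fixes $f'_+$ and annihilates $f'_-$. If the approximation is close enough, then a lift of this projection to a sequence of projections contradicts the choice of $q_n,T_n,f_n$ for large $n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:separative}]
If $K_1(A)=0$, then the index map identifies $K_1(A/I)$ with the kernel of $K_0(I)\to K_0(A)$. So (2) and (3) are equivalent.

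Assume (1), and let $J\coloneqq(A/I)\otimes\Kk$. Then $\Mm(J)$ is a quotient of $\Mm(A\otimes\Kk)$, so it has real rank zero. Hence $K_1(J)$ embeds in $K_1(\Mm(J))=0$, giving~(2).

Assume (3). We may suppose that $A$ is stable. Fix a self-adjoint $S\in\Mm(A)$ with $\|S\|\le1/2$, and fix $0<\eps\le1/4$. Choose an approximate identity of projections $0=e_0\le e_1\le\cdots$ with $\|(1-e_{n+1})Se_n\|<2^{-n}\eps$. Put
\[
d_n\coloneqq e_n-e_{n-1},\qquad R\coloneqq\sum_{n\ge1}(1-e_{n+1})Sd_n,\qquad T\coloneqq S-R-R^*.
\]
Then $T$ is a self-adjoint contraction within $2\eps$ of $S$, and $d_iTd_j=0$ for $|i-j|\ge2$.

Take $\delta$ from Lemma~\ref{lem:cut} and $N\ge2$ with $4/(N-1)<\delta$. For $k\ge0$ let
\[
q_k\coloneqq\sum_{i=1}^Nd_{kN+i},\qquad f_k\coloneqq\sum_{i=1}^N\Big(1-\frac{2(i-1)}{N-1}\Big)d_{kN+i},\qquad T_k\coloneqq q_kTq_k.
\]
Then $\|[T_k,f_k]\|<\delta$. So there are projections $p_k\le q_k$ such that, with $\bar p_k\coloneqq q_k-p_k$, the elements $[p_k,T_k]$, $\bar p_kd_{kN+1}$ and $p_kd_{kN+N}$ have norm less than $\eps$. We have $T=\sum_{k\ge0}T_k+\sum_{k\ge1}(c_k+c_k^*)$ strictly, where $c_k\coloneqq d_{kN+1}Td_{kN}$. Let
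\[
T'\coloneqq\sum_{k\ge0}(p_kT_kp_k+\bar p_kT_k\bar p_k)+\sum_{k\ge1}(p_kc_k\bar p_{k-1}+\bar p_{k-1}c_k^*p_k).
\]
Each $c_k-p_kc_k\bar p_{k-1}$ lies in $q_kAq_{k-1}$ and has norm at most $2\eps$. So $\|T-T'\|\le5\eps$. The projections $r_0\coloneqq p_0$ and $r_k\coloneqq\bar p_{k-1}+p_k$ sum strictly to $1$, and $T'$ belongs to $\prod_kr_kAr_k$. This is a unital subalgebra of $\Mm(A)$ of real rank zero. Hence $S$ is within $8\eps$ of an invertible self-adjoint multiplier.
\end{proof}

\begin{remark}
Suppose that $A$ is the algebra of a row-finite $2$-graph with no sources and that $I$ is gauge-invariant. Then the results of \cite[Section~4]{aHNS} compute the kernel in~(3) from the adjacency matrices.
\end{remark}

\section{Embeddings in simple algebras of real rank zero}\label{sec:embedding}

Our goal here is to enlarge a simple algebra until it has real rank zero, without making it any easier to complete a matrix to a left-invertible one. All algebras, inclusions and representations in this section are unital.

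\subsection{Condition (L)}

We say that an inclusion $B\subseteq D$ satisfies \emph{condition}~\eqref{eq:L} if
\begin{equation}\label{eq:L}\tag{L}
\parbox{0.82\textwidth}{whenever $a,b,c$ are matrices over $B$ and $y$ is a matrix over $D$ such that $b+ayc$ is left-invertible, there is a continuous path $(y_\tau)$ of matrices over $D$ from $y$ to a matrix over $B$ such that every $b+ay_\tau c$ is left-invertible.}
\end{equation}
The matrices may have any compatible rectangular sizes.

\begin{theorem}\label{thm:embedding}
Let $B$ be a simple, separable, unital, infinite-dimensional $C^*$-algebra. Then there is a simple separable $C^*$-algebra $D$ of real rank zero and a unital inclusion $B\subseteq D$ that satisfies~\eqref{eq:L}.
\end{theorem}

We prove this in three steps. The first adjoins one projection and verifies~\eqref{eq:L}, the second restores simplicity, and the third iterates. Before starting, we record the formal properties of the condition.

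\begin{lemma}\label{lem:formal}
\leavevmode
\begin{enumerate}
\item If $B\subseteq C$ and $C\subseteq D$ satisfy~\eqref{eq:L}, then so does $B\subseteq D$.
\item Suppose that each $B\subseteq D_k$ satisfies~\eqref{eq:L}, and let $D_k\to D_{k+1}$ be homomorphisms, not necessarily injective, that fix $B$. Then $B\subseteq\varinjlim D_k$ satisfies~\eqref{eq:L}.
\item Suppose that $B\subseteq D$ satisfies~\eqref{eq:L}. Then $K_1(B)\to K_1(D)$ is surjective, $D$ is stably finite if $B$ is, and~\eqref{eq:K} holds.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), concatenate paths.

For (2), join $y$ by a short line segment to the image of a matrix $y'$ over some $D_k$, keeping $b+ayc$ left-invertible. The image of $b+ay'c$ is left-invertible over $D_l$ for large $l$. Apply~\eqref{eq:L} there, and map the resulting path into the limit.

For (3), taking $b=0$ and $a=c=1$ shows that each left-invertible $y\in M_n(D)$ is joined through left-invertible matrices to some $y_1\in M_n(B)$. Moreover $y$ is invertible if and only if $y_1$ is. This gives the first two assertions. Projections $e,f$ satisfy $e\precsim f$ if and only if $\big(\begin{smallmatrix}fye\\1-e\end{smallmatrix}\big)$ is left-invertible for some $y$. So if $e,f$ are projections over $B$ and $e\oplus1_n\precsim f\oplus1_n$ over $D$, then the same is true over $B$. This gives~\eqref{eq:K}.
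\end{proof}

\subsection{Step 1}

For a self-adjoint contraction $s\in B$, let $B[s]$ be the universal unital $C^*$-algebra generated by a unital image of $B$ and a projection $p$ such that
\begin{equation}\label{eq:relations}
ps_+=s_+\qquad\text{and}\qquad ps_-=0.
\end{equation}
Any representation of $B$ extends to $B[s]$ by sending $p$ to the support projection of $s_+$. So $B\subseteq B[s]$. The relations imply that $p$ commutes with $s$ and that $s=(2p-1)|s|$. By a \emph{polynomial} we mean a formal finite sum of words $b_0pb_1p\cdots pb_n$ with $n\ge0$ and $b_j\in B$. The polynomials have dense image in $B[s]$.

\begin{proposition}\label{prop:step1}
The inclusion $B\subseteq B[s]$ satisfies~\eqref{eq:L}.
\end{proposition}

We will certify left-invertibility by a single matrix inequality over $B$. Obtaining such certificates by separation and the GNS construction is a familiar idea in noncommutative real algebraic geometry; see \cite{HM}. We then deform $p$ into a triangular matrix over $B$ without disturbing the certificate. The next lemma supplies the deformation.

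\begin{lemma}\label{lem:path}
For all $Z$ in a dense subset of $M_N(\C)$ there is a continuous path $g:[0,1]\to M_N(\C)$ of lower-triangular matrices such that $g(0)=0$, $g(1)=1$, and $g(\lambda)^*Z(1-g(\lambda))$ is skew-adjoint for every $\lambda$.
\end{lemma}

\begin{proof}
The matrices whose trailing principal minors are all nonzero are dense. By Gaussian elimination, each has the form $Z=U^*V$ with $U,V$ invertible and lower triangular. For a diagonal matrix $J$ with diagonal entries $\pm i$, consider the lower-triangular matrices
\[
\Theta(\lambda)\coloneqq\lambda U^{-1}+(1-\lambda)V^{-1}J.
\]
The $j$th diagonal entry of $\Theta$ runs along the segment from $J_{jj}/V_{jj}$ to $1/U_{jj}$. This segment contains $0$ for at most one of the two choices of $J_{jj}$. So we can choose $J$ to make every $\Theta(\lambda)$ invertible. Put $g(\lambda)\coloneqq\lambda U^{-1}\Theta(\lambda)^{-1}$. Then $1-g(\lambda)=(1-\lambda)V^{-1}J\Theta(\lambda)^{-1}$. Hence $g(0)=0$, $g(1)=1$, and
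\[
g(\lambda)^*Z(1-g(\lambda))=\lambda(1-\lambda)\,(\Theta(\lambda)^{-1})^*J\,\Theta(\lambda)^{-1}
\]
is skew-adjoint.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:step1}]
Suppose that $b+ayc$ is left-invertible, and let $n$ be its number of columns. After moving along a short segment, we may assume that the entries of $y$ are polynomials. We identify elements such as $p$ and $s_\pm$ with their diagonal amplifications.

There are matrices $L_0,L,R$ over $B$ and a strictly lower-triangular $K\in M_N(B)$ such that
\[
y=L_0+L(1-pK)^{-1}pR.
\]
Indeed, $x=(1-pK)^{-1}pR\zeta$ is the unique solution of the recursion $x=p(R\zeta+Kx)$. The value of a word $b_0pb_1\cdots pb_m$ on $\zeta$ is $b_0x_m$, where $x_1=pb_m\zeta$ and $x_{j+1}=pb_{m-j}x_j$. Sums and matrices of words are handled by taking direct sums of these recursions.

Define matrices over $B$ with $n+N$ columns by
\[
\Sigma\coloneqq(b+aL_0c,\ aL),\qquad P\coloneqq(0,\ 1_N),\qquad Q\coloneqq(Rc,\ K-1_N).
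\]
Let $\Phi\coloneqq\Sigma^*\Sigma+P^*s_-P+Q^*s_+Q$. We claim that there exist $Z\in M_N(\C)$ and $\kappa>0$ such that
\begin{equation}\label{eq:certificate}
\Phi+P^*ZQ+Q^*Z^*P\ge\kappa1\qquad\text{in }M_{n+N}(B).
\end{equation}

Suppose not. Since $\Phi\ge0$, the real vector space
\[
\{\lambda\Phi+P^*ZQ+Q^*Z^*P:\lambda\in\R,\ Z\in M_N(\C)\}
\]
then misses the open cone of positive invertible elements in the self-adjoint part of $M_{n+N}(B)$. By the Hahn--Banach theorem, some state vanishes on this vector space. The GNS construction realises the state by a representation of $B$ on a Hilbert space $H$ and a unit vector $w=(\xi,x)\in H^n\oplus H^N$. Put $z\coloneqq Qw\in H^N$. Then
\[
\Sigma w=0,\qquad s_-x_j=0,\qquad s_+z_j=0,\qquad\langle x_i,z_j\rangle=0\qquad\text{for all }i,j.
\]
Let $\tilde p$ be the projection onto the closed span of $s_+H$ and $x_1,\dots,x_N$. This subspace lies in $\ker s_-$, so $\tilde p$ satisfies~\eqref{eq:relations}. Thus $p\mapsto\tilde p$ extends the representation to $B[s]$. Each $z_j$ is orthogonal to the subspace, so
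\[
\tilde p(Rc\xi+Kx)=\tilde p(x+z)=x.
\]
Hence $x=(1-\tilde pK)^{-1}\tilde pRc\xi$, and therefore $(b+ayc)\xi=\Sigma w=0$. Left-invertibility forces $\xi=0$, and then $x=0$. This contradicts $\|w\|=1$ and proves the claim.

After perturbing $Z$ and decreasing $\kappa$, we may assume that $Z$ admits a path $g$ as in Lemma~\ref{lem:path}. Let $M$ be a common bound for all $\|g(\lambda)\|$ and $\|1-g(\lambda)\|$, and choose $\delta>0$ with
\[
\delta M^2\|P+Q\|^2\le\kappa/2.
\]
Let $\varphi:\R\to[0,1]$ be continuous, equal to $0$ on $(-\infty,-\delta]$ and equal to $1$ on $[\delta,\infty)$. For $\tau\in[0,1]$, functional calculus in the commutative algebra $C^*(1,s,p)$ defines a lower-triangular matrix
\[
G_\tau\coloneqq g\big((1-\tau)p+\tau\varphi(s)\big).
\]
It depends continuously on $\tau$, and $G_0=p$ while $G_1\in M_N(B)$. The matrix $G_\tau^*Z(1-G_\tau)$ is skew-adjoint, and
\begin{equation}\label{eq:penalty}
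G_\tau^*s_-G_\tau+(1-G_\tau)^*s_+(1-G_\tau)\le\delta M^2.
\end{equation}
To check~\eqref{eq:penalty}, evaluate at a character of $C^*(1,s,p)$. If $s\le-\delta$ there, then $G_\tau=0$ and $s_+=0$. If $s\ge\delta$, then $G_\tau=1$ and $s_-=0$. Otherwise $s_++s_-<\delta$.

Since $G_\tau K$ is strictly lower triangular, we can define
\[
X_\tau\coloneqq(1-G_\tau K)^{-1}G_\tau R,\qquad y_\tau\coloneqq L_0+LX_\tau,\qquad W_\tau\coloneqq\begin{pmatrix}1_n\\X_\tau c\end{pmatrix}.
\]
Then $y_0=y$, and $y_1$ is a matrix over $B$. The identity $X_\tau=G_\tau(R+KX_\tau)$ gives
\[
\Sigma W_\tau=b+ay_\tau c,\qquad PW_\tau=G_\tau(P+Q)W_\tau,\qquad QW_\tau=(1-G_\tau)(P+Q)W_\tau.
\]
Multiply~\eqref{eq:certificate} by $W_\tau^*$ on the left and $W_\tau$ on the right. The two terms involving $Z$ cancel. By~\eqref{eq:penalty} and the choice of $\delta$, we obtain
\[
\kappa W_\tau^*W_\tau\le(b+ay_\tau c)^*(b+ay_\tau c)+\tfrac{\kappa}{2}W_\tau^*W_\tau.
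\]
As $W_\tau^*W_\tau\ge1$, each $b+ay_\tau c$ is left-invertible.
\end{proof}

\subsection{Step 2}

Throughout this subsection $B$ is simple, separable and infinite-dimensional.

\begin{proposition}\label{prop:step2}
Let $a\in B$ be self-adjoint and let $\eps>0$. There is a simple separable algebra $D\supseteq B$ such that the inclusion satisfies~\eqref{eq:L} and $a$ is within $2\eps$ of an invertible self-adjoint element of $D$.
\end{proposition}

For self-adjoint contractions $s,t\in B$, write $s\preceq t$ if $ts_+=s_+$ and $ts_-=-s_-$. In that case $t_+s_+=s_+$ and $t_-s_-=s_-$. So the relations~\eqref{eq:relations} for $t$ imply those for $s$, and there is a surjection $B[s]\to B[t]$ fixing $B$ and $p$. We will obtain $D$ as a direct limit along such surjections.

Let $\psi:\R\to[-1,1]$ be the odd function that is $0$ on $[0,1]$, linear on $[1,2]$ and $1$ on $[2,\infty)$. Then $\psi(z)\preceq\psi(2z)$ for every self-adjoint $z\in B$. Let $\mathcal F$ be the universal unital $C^*$-algebra generated by $B$ and a self-adjoint contraction $r$. For each self-adjoint contraction $\rho\in B$, let $\ev_\rho:\mathcal F\to B$ be the homomorphism that fixes $B$ and sends $r$ to $\rho$.

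\begin{lemma}\label{lem:retractions}
For every $m\in\mathcal F$ we have $\|m\|=\sup_\rho\|\ev_\rho(m)\|$.
\end{lemma}

\begin{proof}
It suffices to prove the inequality $\le$ for $m$ in the $*$-algebra generated by $B$ and $r$. A faithful representation of $\mathcal F$ on a separable Hilbert space consists of a representation $\pi$ of $B$ and a self-adjoint contraction $S$. Let $\pi_0$ be an irreducible representation of $B$. Both $\pi$ and $\pi_0$ are faithful, and their ranges contain no nonzero compact operators. So Voiculescu's theorem \cite{Voiculescu} gives unitaries $U_k$ such that $U_k\pi(b)U_k^*\to\pi_0(b)$ in norm for all $b\in B$.

Let $m_k$ be the image of $m$ in the representation determined by $\pi_0$ and $U_kSU_k^*$. Then $\|m_k\|\to\|m\|$. By Kaplansky's density theorem, $U_kSU_k^*$ is a strong limit of operators $\pi_0(\rho)$ with $\rho$ a self-adjoint contraction. Hence $m_k$ is a strong limit of operators $\pi_0(\ev_\rho(m))$, and $\|m_k\|\le\sup_\rho\|\ev_\rho(m)\|$.
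\end{proof}

\begin{lemma}\label{lem:decide}
Let $z\in B$ be self-adjoint and let $\beta$ be a polynomial. There is a self-adjoint $z'\in B$ with $\psi(z)\preceq\psi(z')$ for which one of the following holds:
\begin{enumerate}
\item $\|\beta(p)\|\le1$ in $B[\psi(z')]$; or
\item the image of $\beta(p)$ has norm at least $1/2$ in every nonzero quotient of $B[\psi(z')]$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $t\coloneqq\psi(2z)$. If $\|\beta(p)\|\le1$ in $B[t]$, take $z'=2z$. So suppose that $\|\beta(p)\|>1$ in $B[t]$.

We first compare $\beta(p)$ with an element of $B$. Let $s\in B$ be any self-adjoint contraction, and put $q\coloneqq(1+s)/2$. In $B[s]$ we have $p-q=\frac12(2p-1)(1-|s|)$. Replacing the occurrences of $p$ in $\beta$ by $q$ one at a time, from right to left, gives
\[
\beta(p)-\beta(q)=\sum_{j=1}^lu_j(1-|s|)v_j(q).
\]
Here $v_1,\dots,v_l$ are words that depend only on $\beta$, and the norms of the elements $u_j\in B[s]$ are bounded in terms of $\beta$ alone. So there is a constant $C$, depending only on $\beta$, such that
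\begin{equation}\label{eq:lower}
\mu(s)\coloneqq\beta(q)^*\beta(q)-C\sum_{j=1}^lv_j(q)^*(1-|s|)^2v_j(q)\le2\beta(p)^*\beta(p)\qquad\text{in }B[s].
\end{equation}
The formula for $\mu(s)$ makes sense for a self-adjoint contraction in any algebra containing $B$.

Put $k\coloneqq1-|t|$ and $\tilde z\coloneqq4(t+krk)\in\mathcal F$. The homomorphism $\mathcal F\to B[t]$ with $r\mapsto2p-1$ sends $\tilde z$ to $4(2p-1)(|t|+k^2)$. Since $|t|+k^2\ge3/4$, it sends $\psi(\tilde z)$ to $2p-1$, and hence sends $\mu(\psi(\tilde z))$ to $\beta(p)^*\beta(p)$. Thus $\|\mu(\psi(\tilde z))_+\|>1$. By Lemma~\ref{lem:retractions}, there is a self-adjoint contraction $\rho\in B$ such that $z'\coloneqq4(t+k\rho k)$ satisfies
\[
\|\mu(\psi(z'))_+\|>1\qquad\text{in }B.
\]

Since $\psi(z)\preceq t$, we have $k\psi(z)_\pm=0$, and so $z'\psi(z)_\pm=\pm4\psi(z)_\pm$. Hence $\psi(z)\preceq\psi(z')$. Finally, $B$ is simple, so it embeds in every nonzero quotient of $B[\psi(z')]$. In such a quotient the spectrum of $\mu(\psi(z'))$ therefore meets $(1,\infty)$, and~\eqref{eq:lower} gives $2\|\beta(p)\|^2>1$ there. So (2) holds.
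\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:step2}]
List the polynomials with coefficients in a countable dense subset of $B$ as $\beta_1,\beta_2,\dots$. Put $z_0\coloneqq a/\eps$, and obtain $z_k$ by applying Lemma~\ref{lem:decide} to $z_{k-1}$ and $\beta_k$. Let $D\coloneqq\varinjlim B[\psi(z_k)]$. Then $D$ is a quotient of every $B[\psi(z_k)]$, and the elements $\beta_k(p)$ are dense in it. The inclusion $B\subseteq D$ satisfies~\eqref{eq:L} by Proposition~\ref{prop:step1} and Lemma~\ref{lem:formal}(2).

Suppose that $J$ is a nonzero proper ideal of $D$. Choose $k$ so that $\beta_k(p)$ is within $1/4$ of an element of $J$ of norm $2$. Then $\|\beta_k(p)\|>1$ in $D$, and hence in $B[\psi(z_k)]$. But its image in the nonzero quotient $D/J$ has norm at most $1/4$. This contradicts the choice of $z_k$, so $D$ is simple.

Let $a'\coloneqq(a-\eps)_+-(a+\eps)_-$. The elements $a'_\pm$ lie in the ideals of $C^*(1,a)$ generated by $\psi(z_0)_\pm$. So $pa'_+=a'_+$ and $pa'_-=0$ in $D$. Therefore the self-adjoint element $a'+\eps(2p-1)$ has square $(|a'|+\eps)^2$. It is invertible and within $2\eps$ of $a$.
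\end{proof}

\subsection{Step 3 and proof of Theorem~\ref{thm:embedding}}

What is left is bookkeeping.

\begin{proof}[Proof of Theorem~\ref{thm:embedding}]
Choose a sequence of pairs $(i_k,j_k)_{k\ge0}$ of nonnegative integers in which $i_k\le k$ and every pair occurs infinitely often. We construct simple separable algebras $B=D_0\subseteq D_1\subseteq\cdots$. Given $D_k$, fix a dense sequence $(a_{k,j})_{j\ge0}$ in its self-adjoint part. Then obtain $D_{k+1}$ by applying Proposition~\ref{prop:step2} to $a_{i_k,j_k}\in D_k$ with $\eps=2^{-k}$.

The limit $D$ is simple and separable. Each $a_{i,j}$ is a limit of invertible self-adjoint elements of $D$, so $D$ has real rank zero. Lemma~\ref{lem:formal}(1) and~(2) show that $B\subseteq D$ satisfies~\eqref{eq:L}.
\end{proof}

\section{Multiplier algebras of simple algebras}\label{sec:main}

Let $X\coloneqq[-1,1]\times[0,1]$. We say that a unital inclusion $C(X)\subseteq D$ satisfies the \emph{winding condition} if
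\begin{equation}\label{eq:W}\tag{W}
\parbox{0.82\textwidth}{$F+yc$ is not left-invertible whenever $y\in D$, the function $c\in C(X)$ vanishes on $\partial X$, and $F\in C(X)$ is nowhere zero on $\partial X$ with nonzero winding number there.}
\end{equation}
For $D=C(X)$, this condition expresses the fact that the Bott class of the open rectangle is a nonzero element of the kernel of $K_0(C_0(X\setminus\partial X))\to K_0(C(X))$. So it is a version of the obstruction in Theorem~\ref{thm:separative}. But it does not mention ideals, and it can hold in a simple algebra. The direct limit in the next proof is of the kind introduced by Villadsen \cite{Villadsen}.

\begin{proposition}\label{prop:winding}
There is a simple, separable, unital, stably finite $C^*$-algebra $D$ of real rank zero with $K_1(D)=0$, and a unital inclusion $C(X)\subseteq D$ that satisfies~\eqref{eq:W}.
\end{proposition}

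\begin{proof}
For $k\ge0$, let $Y_k\coloneqq\prod_{0\le j<k}\C P^{2^j}$, and let $\gamma_j$ be the tautological line bundle of the $j$th factor. We suppress pullbacks along coordinate projections. The bundle $V_k\coloneqq\bigoplus_{j<k}\gamma_j^{\oplus2^j}$ has rank $2^k-1$. Its Euler class $\prod_{j<k}c_1(\gamma_j)^{2^j}$ generates the top integral cohomology group of $Y_k$.

Let $\theta$ be the trivial line bundle, and let $B_k$ be the algebra of endomorphisms of $\theta\oplus V_k$ over $X\times Y_k$. Thus $B_0=C(X)$. Choose points $\omega_k\in X\times Y_k$ so that, for each $j$, the images of the $\omega_k$ with $k\ge j$ are dense in $X\times Y_j$. Identify the fibre of $\theta\oplus V_k$ at $\omega_k$ with $\C^{2^k}$, and define unital embeddings
\[
B_k\to B_{k+1},\qquad b\mapsto b\oplus\big(b(\omega_k)\otimes1_{\gamma_k}\big).
\]
Let $B\coloneqq\varinjlim B_k$. A nonzero element of $B_j$ has an image in some $B_k$ that is nonzero at $\omega_k$. Its image in $B_{k+1}$ then vanishes nowhere, and so is full. Hence $B$ is simple. It is separable, infinite-dimensional and stably finite. Since $K^1(X\times Y_k)=0$ for all $k$, we have $K_1(B)=0$.

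We claim that $C(X)\subseteq B$ satisfies~\eqref{eq:W}. Suppose that $F+yc$ is left-invertible, with $F$ and $c$ as in that condition. By openness we may assume that $y\in B_k$. Let $\xi$ be the unit section of $\theta$. Functions in $C(X)$ act on $\xi$ by pointwise multiplication. So
\[
(F+yc)\xi=F\cdot\xi+c\cdot y\xi
\]
is a nowhere-zero section of $\theta\oplus V_k$ that restricts to $(F,0)$ on $\partial X\times Y_k$. Hence the relative Euler class determined by $(F,0)$ vanishes in $H^*(X\times Y_k,\partial X\times Y_k;\Z)$. On the other hand, this class is the cross product of the winding number of $F$, regarded as an element of $H^2(X,\partial X;\Z)\cong\Z$, with the Euler class of $V_k$. It is nonzero by the K\"unneth theorem. This contradiction proves the claim.

Let $D\supseteq B$ be given by Theorem~\ref{thm:embedding}. By Lemma~\ref{lem:formal}(3), $D$ is stably finite and $K_1(D)=0$. If $F+yc$ were left-invertible for some $y\in D$, then by~\eqref{eq:L} it would be left-invertible for some $y\in B$. So $C(X)\subseteq D$ satisfies~\eqref{eq:W}.
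\end{proof}

To turn this into a statement about multipliers, we place one edge of $X$ at infinity.

\begin{theorem}\label{thm:main}
There is a simple, separable, nonunital, stably finite $C^*$-algebra $A$ of real rank zero with $K_1(A)=0$, and a self-adjoint contraction $T\in\Mm(A)$ whose image in $\Mm(A)/A$ has distance $1$ from the invertible self-adjoint elements. In particular, neither $\Mm(A)$ nor $\Mm(A)/A$ has real rank zero.
\end{theorem}

\begin{proof}
Take $C(X)\subseteq D$ as in Proposition~\ref{prop:winding}, and let $t,h\in C(X)$ be the first and second coordinate functions. Put $A\coloneqq\overline{hDh}$. This is a full hereditary subalgebra of $D$. So it is simple, separable, stably finite and of real rank zero, and $A\otimes\Kk\cong D\otimes\Kk$ by \cite{BrownStable}. Hence $K_1(A)=0$. Since $0$ is not isolated in the spectrum of $h$, the algebra $A$ is nonunital.

Because $C(X)$ commutes with $h$, the space $E\coloneqq C(X)+A$ is a unital $C^*$-subalgebra of $D$ containing $A$ as an ideal. Let $\sigma:E\to\Mm(A)$ be the canonical homomorphism, and put $T\coloneqq\sigma(t)$.

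The distance in question is at most $\|T\|\le1$. Suppose that it is less than $1$. Then there is a self-adjoint $S\in\Mm(A)$ that is invertible modulo $A$ and satisfies $\|S-T\|<1$. Choose $0<\nu\le1$ such that $d\coloneqq(\nu-S^2)_+$ belongs to $A$. Then $\|d\|\le1$ and $S^2\ge\nu-d$.

The elements $h^{1/n}$ form an approximate identity for $A$. By Subsection~\ref{ss:mult}, there is a convex combination $u$ of them such that $f\coloneqq\sigma(2u-1)$ satisfies
\[
\|[S,f]\|<\nu/4\qquad\text{and}\qquad\|fdf-d\|<\nu/4.
\]
Then $f^2\ge fdf\ge d-\nu/4$. So
\[
(S\pm if)^*(S\pm if)=S^2+f^2\pm i[S,f]\ge\nu/2,
\]
and $S+if$ is invertible in $\Mm(A)$.

Let $F\coloneqq t+i(2u-1)\in C(X)$. The function $u$ equals $0$ where $h=0$ and equals $1$ where $h=1$. Hence $|F|\ge1$ on $\partial X$. The same bound holds along the straight-line homotopy from $F$ to $t+i(2h-1)$, so $F$ has winding number $1$ on $\partial X$. The function $c\coloneqq(1-|F|^2)_+^{1/2}$ vanishes on $\partial X$. In particular it vanishes where $h$ does, so $c\in A$.

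We have $\|(S+if)-\sigma(F)\|=\|S-T\|<1$. So Lemma~\ref{lem:localise} gives $w\in\Mm(A)$ such that $\sigma(F)+wc^2$ is invertible. Put $y\coloneqq wc\in A$. Then $F+yc\in E$ has invertible image under $\sigma$. Its image in $E/A$ is that of $F$, which is invertible because $|F|^2+c^2\ge1$ and $c\in A$. The homomorphism $E\to\Mm(A)\oplus E/A$ is unital and injective. Therefore $F+yc$ is invertible in $E$, and hence in $D$. This contradicts~\eqref{eq:W}.

So the distance is $1$, and $\Mm(A)/A$ does not have real rank zero. Since real rank zero passes to quotients, $\Mm(A)$ does not have it either.
\end{proof}

Stabilising does not remove the obstruction.

\begin{corollary}\label{cor:stable}
There is a simple, separable, unital, stably finite $C^*$-algebra $D$ of real rank zero with $K_1(D)=0$ such that neither $\Mm(D\otimes\Kk)$ nor $\Mm(D\otimes\Kk)/(D\otimes\Kk)$ has real rank zero.
\end{corollary}

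\begin{proof}
In the proof of Theorem~\ref{thm:main} we have $D\otimes\Kk\cong A\otimes\Kk$. The projection $1\otimes e_{11}$ realises $\Mm(A)$ as a corner of $\Mm(A\otimes\Kk)$, and $\Mm(A)/A$ as a corner of its corona algebra. Real rank zero passes to corners.
\end{proof}

\begin{remark}
The algebra $D$ satisfies conditions (2) and (3) of Theorem~\ref{thm:separative}. So separativity cannot be dropped from that theorem, and the first Brown--Pedersen conjecture cannot be repaired by asking that $K_1$ vanish on all quotients.
\end{remark}

\section{Examples}\label{sec:examples}

We give one example for each of the two obstructions. In the first, an index map decides the question. In the second, both boundary maps vanish.

\subsection{} We use the conventions of \cite{Raeburn} for directed graphs. For $n\ge2$, let $E_n$ be the graph with vertices $v_1,v_2,w_1,w_2,\dots$ and the following edges: $n$ loops at each $v_i$, one edge in each direction between $v_1$ and $v_2$, one edge from $w_1$ to $v_1$, and one edge from each $w_{j+1}$ to $w_j$. Every vertex on a cycle is the base of at least two return paths. So $C^*(E_n)$ has real rank zero \cite{JP} and all its ideals are gauge-invariant. It is separative by \cite{AMP}. Its only nontrivial ideal $I$ corresponds to the saturated hereditary set $H\coloneqq\{w_j:j\ge1\}$.

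The group $K_1(C^*(E_n))$ is the kernel of the endomorphism of $\Z E_n^0$ given by
\[
\delta_{v_1}\mapsto(1-n)\delta_{v_1}-\delta_{v_2}-\delta_{w_1},\qquad\delta_{v_2}\mapsto(1-n)\delta_{v_2}-\delta_{v_1},\qquad\delta_{w_j}\mapsto\delta_{w_j}-\delta_{w_{j+1}}.
\]
Likewise $K_1(C^*(E_n)/I)$ is the kernel of $\big(\begin{smallmatrix}1-n&-1\\-1&1-n\end{smallmatrix}\big)$. The latter kernel is zero for $n\ge3$, and is generated by $(1,-1)$ for $n=2$. The former is always zero. Indeed, summing the coefficients of the image over $H$ shows that an element of the kernel has no $\delta_{v_1}$-term. It then has no $\delta_{v_2}$-term, and the map is injective on $\Z H$.

So all these algebras have trivial $K_1$-group, while Theorem~\ref{thm:separative} shows that $\Mm(C^*(E_n)\otimes\Kk)$ has real rank zero precisely when $n\ge3$. The case $n=2$ is an instance of the phenomenon in \cite{Thiel}.

\subsection{} Let $A$, $t$, $h$ and $T$ be as in the proof of Theorem~\ref{thm:main}. If a continuous function $g(t)$ belongs to $A$, then $h^{1/n}g(t)\to g(t)$ uniformly on $X$, and so $g=0$. We therefore have a split extension
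\[
0\to A\to C^*(1,t)+A\to C([-1,1])\to0.
\]
Its ideal is simple of real rank zero, all three algebras are stably finite with trivial $K_1$-groups, and both boundary maps vanish.

Nevertheless, the extension is not quasidiagonal. For suppose that $A$ had an increasing approximate identity of projections $e_n$ with $\|[e_n,T]\|\to0$. Pass to a subsequence for which these norms are summable, and put $e_0=0$ and $d_n\coloneqq e_n-e_{n-1}$. Then $T$ agrees modulo $A$ with $\sum_nd_nTd_n$. This element lies in the unital subalgebra $\prod_nd_nAd_n$ of $\Mm(A)$, which has real rank zero. So the image of $T$ in $\Mm(A)/A$ would be a limit of invertible self-adjoint elements, contrary to Theorem~\ref{thm:main}. The same argument shows that $T$ cannot be diagonalised modulo $A$, so the Weyl--von Neumann theorem fails for $A$.

\begin{thebibliography}{99}

\bibitem{ABCPV} P. Ara, J. Bosa, L. Cantier, E. Pardo and E. Vilalta, \emph{Super adaptable graphs and the realization problem}, arXiv:2609.21420.

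\bibitem{AGOP} P. Ara, K.R. Goodearl, K.C. O'Meara and E. Pardo, \emph{Separative cancellation for projective modules over exchange rings}, Israel J. Math. \textbf{105} (1998), 105--137.

\bibitem{AMP} P. Ara, M.A. Moreno and E. Pardo, \emph{Nonstable $K$-theory for graph algebras}, Algebr. Represent. Theory \textbf{10} (2007), 157--178.

\bibitem{Blackadar} B. Blackadar, \emph{$K$-theory for operator algebras}, second edition, Cambridge University Press, 1998.

\bibitem{BrownStable} L.G. Brown, \emph{Stable isomorphism of hereditary subalgebras of $C^*$-algebras}, Pacific J. Math. \textbf{71} (1977), 335--348.

\bibitem{BrownInt} L.G. Brown, \emph{Interpolation by projections in $C^*$-algebras of real rank zero}, J. Operator Theory \textbf{26} (1991), 383--387.

\bibitem{BrownIR} L.G. Brown, \emph{On the property IR of Friis and R{\o}rdam}, Banach J. Math. Anal. \textbf{13} (2019).

\bibitem{BP} L.G. Brown and G.K. Pedersen, \emph{$C^*$-algebras of real rank zero}, J. Funct. Anal. \textbf{99} (1991), 131--149.

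\bibitem{FR} P. Friis and M. R{\o}rdam, \emph{Approximation with normal operators with finite spectrum, and an elementary proof of a Brown--Douglas--Fillmore theorem}, Pacific J. Math. \textbf{199} (2001), 347--366.

\bibitem{HM} J.W. Helton and S.A. McCullough, \emph{A Positivstellensatz for non-commutative polynomials}, Trans. Amer. Math. Soc. \textbf{356} (2004), 3721--3737.

\bibitem{aHNS} A. an Huef, A.C.S. Ng and A. Sims, \emph{Stably finite extensions of rank-two graph $C^*$-algebras}, arXiv preprint, November 2021.

\bibitem{JP} J.A. Jeong and G.H. Park, \emph{Graph $C^*$-algebras with real rank zero}, J. Funct. Anal. \textbf{188} (2002), 216--226.

\bibitem{Lin93} H. Lin, \emph{Exponential rank of $C^*$-algebras with real rank zero and the Brown--Pedersen conjectures}, J. Funct. Anal. \textbf{114} (1993), 1--11.

\bibitem{Lin95} H. Lin, \emph{Generalized Weyl--von Neumann theorems (II)}, Math. Scand. \textbf{77} (1995), 129--147.

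\bibitem{Lin96} H. Lin, \emph{Approximation by normal elements with finite spectra in $C^*$-algebras of real rank zero}, Pacific J. Math. \textbf{173} (1996), 443--489.

\bibitem{PedersenBook} G.K. Pedersen, \emph{$C^*$-algebras and their automorphism groups}, Academic Press, 1979.

\bibitem{PedersenSAW} G.K. Pedersen, \emph{$SAW^*$-algebras and corona $C^*$-algebras, contributions to non-commutative topology}, J. Operator Theory \textbf{15} (1986), 15--32.

\bibitem{Raeburn} I. Raeburn, \emph{Graph algebras}, CBMS Regional Conference Series in Mathematics \textbf{103}, Amer. Math. Soc., 2005.

\bibitem{Rordam88} M. R{\o}rdam, \emph{Advances in the theory of unitary rank and regular approximation}, Ann. of Math. (2) \textbf{128} (1988), 153--172.

\bibitem{Spielberg} J.S. Spielberg, \emph{Embedding $C^*$-algebra extensions into AF algebras}, J. Funct. Anal. \textbf{81} (1988), 325--344.

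\bibitem{Thiel} H. Thiel, \emph{Real rank of some multiplier algebras}, arXiv preprint, 2024.

\bibitem{Villadsen} J. Villadsen, \emph{On the stable rank of simple $C^*$-algebras}, J. Amer. Math. Soc. \textbf{12} (1999), 1091--1102.

\bibitem{Voiculescu} D. Voiculescu, \emph{A non-commutative Weyl--von Neumann theorem}, Rev. Roumaine Math. Pures Appl. \textbf{21} (1976), 97--113.

\bibitem{Zhang} S. Zhang, \emph{Certain $C^*$-algebras with real rank zero and their corona and multiplier algebras. Part I}, Pacific J. Math. \textbf{155} (1992), 169--197.

\end{thebibliography}

\end{document}
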